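\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Gen}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\title{Interacting diffusions and hierarchical migration:\\ survival at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study interacting Feller diffusions with logistic growth whose islands are indexed by the hierarchical group. Our main result is that the population survives at its critical capacity if the migration rates decay quickly, for instance like a stretched exponential of the block volume. The survival probability and the equilibrium density are then discontinuous. If the rates decay like a power, the critical population dies out. We also determine which rates allow survival for large capacities. All three results hold for the contact process as well. This appears to give the first translation invariant contact process that survives at its critical point. For regularly decaying rates, it also closes the gap between the extinction and survival conditions of Athreya and Swart.
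\end{abstract}

\noindent{\bf Keywords:} island model; hierarchical group; local regulation; contact process; discontinuous phase transition; metastability.\\
{\bf AMS MSC:} 60K35; 60J60; 92D25.

\section{Introduction}

A population that is subdivided into islands and regulated by local competition is commonly modelled by the system
\begin{equation}\label{eq:X}
dX_t(i)=\Big[\sum_{j\in G}X_t(j)m(i-j)-X_t(i)+\gamma X_t(i)\big(K-X_t(i)\big)\Big]dt+\sqrt{2\beta X_t(i)}\,dB_t(i),\quad i\in G.
\end{equation}
Here $G$ is a countable abelian group, $m$ is a probability distribution on $G$, and the $B(i)$ are independent standard Brownian motions. The component $X_t(i)$ is the population size on island $i$. Mass migrates at rate one according to $m$. The constants $\beta,\gamma>0$ measure the strength of branching and of competition, and $K>0$ is the capacity of an island.

There is a critical capacity $K_c\in(0,\infty]$ below which a finite population dies out and above which it can survive. Hutzenthaler (2012) \cite{H12} proved that the total mass is dominated by that of the virgin island model, a tree of excursions in which every migrant settles on an unpopulated island. This gives a lower bound for $K_c$ that is valid for all $G$ and $m$. It leaves open whether $K_c$ is finite, and what happens at $K_c$.

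The tree of excursions dies out at its own critical capacity, as critical branching processes do. One would expect the same of \eqref{eq:X}, since the system is monotone, translation invariant and free of any cooperation between individuals. We show in Theorem~\ref{thm:jump} that this expectation is wrong. The geography is the hierarchical group, in which islands are grouped into blocks of $N$ islands, these into blocks of $N^2$ islands, and so on. Let $\alpha_n$ be the rate of migration within a block of $N^n$ islands. Under a mild regularity assumption we find the following picture.
\begin{itemize}
\item If $\alpha_n$ decays like a power of $N^n$, then $K_c<\infty$ and the critical population dies out.
\item If $\alpha_n$ decays much faster, but $\sum_nN^{-n}\log(1/\alpha_n)<\infty$, then $K_c<\infty$ and the critical population \emph{survives}.
\item If this series diverges, then $K_c=\infty$.
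\end{itemize}

The reason can be seen from a heuristic recursion. Regard a block of $N^n$ islands as one large island that is either occupied or empty. Let $r_n$ be the mean number of neighbouring blocks that it colonizes during its lifetime. The next larger block becomes empty only if its $N$ sub-blocks die in quick succession, before any of them is recolonized. For large $r_n$ this multiplies the lifetime by about $r_n^{N-1}$, so that
\begin{equation}\label{eq:heur}
r_{n}\approx\frac{\alpha_{n+1}}{\alpha_{n}}\,r_{n-1}^N.
\end{equation}
This recursion is unstable. If an orbit falls below one, then the population dies out. The critical capacity corresponds to the lowest orbit that avoids this. If $\alpha_{n}/\alpha_{n+1}$ is bounded, then so is the critical orbit, and the population runs a fixed risk of extinction on every level. If $\alpha_{n}/\alpha_{n+1}$ grows quickly, then the critical orbit grows too. The risks $1/r_n$ are then summable, and the population survives.

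We now describe related work. Etheridge (2004) \cite{E04} proved survival of \eqref{eq:X} on $\Z^d$ for large $K$. Hutzenthaler and Wakolbinger (2007) \cite{HW07} proved extinction for small $K$ and established self-duality. The hierarchical group was proposed as a geography by Sawyer and Felsenstein (1983) \cite{SF83}. It is a standard setting for interacting diffusions, see Dawson and Greven (1993) \cite{DG93}.

Critical behaviour has mostly been studied for the contact process, in which an island carries at most one individual. The critical contact process dies out on $\Z^d$ by Bezuidenhout and Grimmett (1990) \cite{BG90}, and on nonamenable groups by Swart (2009) \cite{S09}. Bethuelsen and Namugera (2026) \cite{BN26} treat long-range kernels on $\Z^d$ under decay conditions. Salzano and Schonmann (1999) \cite{SS99} found discontinuous survival probabilities on inhomogeneous graphs. We know of no earlier translation invariant example.

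The closest work is that of Athreya and Swart (2010) \cite{AS10} on the contact process on the hierarchical group. They show that it always dies out if $\liminf_nN^{-n}\log\sum_{j\ge n}\alpha_j=-\infty$. They also show that it can survive if $\sum_nN^{-n}\log(1/\alpha_n)<\infty$ and $N$ is a power of two, with a stronger condition for other $N$. They ask whether the first condition is sharp. We show that it is not, and that for regularly decaying rates the series condition is necessary and sufficient for every $N$.

In unoriented percolation, discontinuous transitions are known for one-dimensional $1/|x-y|^2$ models by Aizenman and Newman (1986) \cite{AN86}, and on the hierarchical lattice by B\"aumler and Hutchcroft (2025) \cite{BH25}. In both cases the discontinuity is confined to kernels on the border of having no phase transition. Here it occurs for a wide range of decay rates.

\section{The hierarchical island model}\label{sec:model}

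Fix an integer $N\geq2$ and let $G=\bigoplus_{n\geq1}\Z/N\Z$. Let $G_n$ be the subgroup of sequences that vanish after the $n$-th coordinate. Its cosets are called \emph{$n$-blocks}, and they have volume $V_n=N^n$. Let $\1_n$ be the indicator function of $G_n$ and put $u_n=\1_n/V_n$. We consider migration kernels of the form
\begin{equation}
m=\sum_{n\geq1}\alpha_nu_n .
\end{equation}
Apart from its value at $0$, every kernel that is a non-increasing function of the hierarchical distance has this form. The following assumption is in force throughout the paper.

\begin{assumption}\label{a:rates}
The rates $\alpha_n$ are strictly positive, sum to one, and satisfy $\limsup_{n}\alpha_{n+1}/\alpha_n<1$.
\end{assumption}

\noindent
In particular, the tail $c_n=\sum_{j>n}\alpha_j$ is at most a constant times $\alpha_{n+1}$.

We write $|x|=\sum_ix(i)$ and $\scal xy=\sum_ix(i)y(i)$. Initial states $x\in[0,\infty)^G$ always satisfy $|x|<\infty$. We put
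\[
Z_t=\int_0^t|X_u|\,du,\qquad Z=Z_\infty,\qquad \theta(x)=\P^x[X_t\neq0\text{ for all }t\ge0].
\]
Equation \eqref{eq:X} has a unique strong solution, which is monotone in $x$ and in $K$ \cite[Proposition 2.1, Lemma 3.3]{HW07}. The process started from infinity converges to a translation invariant equilibrium $\bar\nu$ with finite density, and \eqref{eq:X} is self-dual for the function $\exp(-\frac\gamma\beta\scal xy)$ \cite[Theorems 2 and 3]{HW07}. Together these facts give
\begin{equation}\label{eq:nu}
\theta(x)=\int\big(1-e^{-\frac\gamma\beta\scal xy}\big)\,\bar\nu(dy).
\end{equation}
Hence $\theta$ is continuous on $\ell^1$, and either $\theta\equiv0$ or $\theta(x)>0$ for all $x\neq0$. We say that the population \emph{dies out} in the first case and \emph{survives} in the second. The critical capacity $K_c$ is the infimum of all $K$ for which it survives. By \cite{H12}, $K_c>0$.

The \emph{level $n$ process} is obtained by replacing $m$ in \eqref{eq:X} with $\sum_{j\leq n}\alpha_ju_j$. Emigration still takes place at rate one, but migrants of level higher than $n$ are lost. Different $n$-blocks then evolve independently. We write $\P_n$ and $\E_n$ for this process and define
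\begin{equation}
\chi_n=\sup_{\eps>0}\frac1\eps\,\E_n^{\eps\delta_0}[Z].
\end{equation}
Thus $c_n\chi_n$ is the mean mass that leaves an $n$-block, per unit mass of founders. It plays the role of the mean offspring in a tree of excursions whose vertices are $n$-blocks. For $n=0$ it is the quantity in the extinction criterion of \cite{H12}.

\section{Main results}\label{sec:results}

We begin with the existence of a phase transition.

\begin{theorem}\label{thm:criterion}
We have $K_c<\infty$ if and only if
\begin{equation}\label{eq:sum}
\sum_{n\geq1}\frac{1}{V_n}\log\frac1{\alpha_n}<\infty .
\end{equation}
\end{theorem}

\noindent
The next theorem is our main result. For quickly decaying rates, the comparison with trees of excursions detects every case of extinction once it is applied to blocks. This forces survival at $K_c$.

\begin{theorem}\label{thm:jump}
Suppose that \eqref{eq:sum} holds and that
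\begin{equation}\label{eq:fast}
\alpha_{n+1}\leq V_n^{-11N}\alpha_n\quad\text{for all large }n.
\end{equation}
Then the population survives if and only if
\begin{equation}\label{eq:all}
c_n\chi_n\geq1\quad\text{for all }n\geq0 .
\end{equation}
Moreover, $K_c<\infty$ and the population survives at $K=K_c$.
\end{theorem}

\begin{corollary}
Suppose that \eqref{eq:sum} and \eqref{eq:fast} hold, and let $x\neq0$. For $K<K_c$ we have $\E^x[Z]<\infty$, and both $\theta(x)$ and the equilibrium density $\int y(0)\,\bar\nu(dy)$ vanish. At $K=K_c$ both are strictly positive.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:jump} with \eqref{eq:nu} and with Lemma~\ref{l:tree} below.
\end{proof}

For polynomially decaying rates the transition is continuous.

\begin{theorem}\label{thm:cont}
Suppose that $\liminf_n\alpha_{n+1}/\alpha_n>0$. Then $K_c<\infty$, the population dies out at $K=K_c$, and $\theta(x)\to0$ as $K\downarrow K_c$ for every $x$.
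\end{theorem}

\noindent
These theorems are proved in Section~\ref{sec:proofs}. Some examples are given in the following table.
\begin{center}
\begin{tabular}{l|l}
$\alpha_n$ proportional to & phase transition\\ \hline
$V_n^{-\sigma}$, $\sigma>0$ & continuous\\
$\exp(-n^{r})$, $r>2$ & discontinuous\\
$\exp(-V_n^{\sigma})$, $0<\sigma<1$ & discontinuous\\
$\exp(-V_n/n^{r})$, $r>1$ & discontinuous\\
$\exp(-V_n/n)$ & none
\end{tabular}
\end{center}
If $z\in G_n\setminus G_{n-1}$ is given the norm $\|z\|=V_n^{1/d}$, so that $G$ has dimension $d$, then the discontinuous case includes the exponential kernel $m(z)\propto e^{-\|z\|}$ for every $d\geq2$.

Now consider the contact process on $G$. An infected site $i$ infects $j$ at rate $m(j-i)$ and recovers at rate $\delta>0$. Let $\delta_c\geq0$ be the supremum of all $\delta$ for which the infection survives with positive probability from a single site.

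\begin{theorem}\label{thm:contact}
We have $\delta_c>0$ if and only if \eqref{eq:sum} holds. If \eqref{eq:sum} and \eqref{eq:fast} hold, then the contact process survives at $\delta=\delta_c$. If $\liminf_n\alpha_{n+1}/\alpha_n>0$, then it dies out at $\delta=\delta_c$.
\end{theorem}

\noindent
The proof is given in Section~\ref{sec:contact}.

\begin{remark}
We do not determine the order of the transition for rates between those of Theorems~\ref{thm:jump} and~\ref{thm:cont}. The recursion \eqref{eq:heur} suggests that for $\alpha_n\propto(n!)^{-r}$ the critical population survives exactly if $r>N-1$. Our estimates lose powers of $V_n$ and do not reach this scale.
\end{remark}

\section{The lifetime of a block}\label{sec:block}

\subsection{Outline}

We study the probability
\[
F_n(t)=\inf_{x\in[0,\infty)^{G_n}}\P_n^x[X_t=0]
\]
that an $n$-block is empty at time $t$ even from the most favourable initial state. Four estimates replace the heuristic \eqref{eq:heur}.

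Subsection~\ref{ssec:tree} shows that the population dies out if, on some level, blocks are too short-lived. This is the comparison with a tree of excursions. Subsection~\ref{ssec:upper} bounds the lifetime of a block from above in terms of its sub-blocks, and Subsection~\ref{ssec:lower} bounds it from below. These two bounds prove Theorem~\ref{thm:criterion}.

They do not suffice for Theorem~\ref{thm:jump}. The upper bound shows that a critical $n$-block is unlikely to die before time $1/(V_{n+1}\alpha_{n+1})$. To be sure of colonizing its neighbours, it has to live longer by a power of $V_n$. So we must exclude that it dies at a nearly deterministic time in between. This is done in Subsection~\ref{ssec:memory}. There we show, for every value of $K$, that a block forgets its initial state and that its lifetime is nearly memoryless.

\subsection{Preliminaries}

Put $b=\sqrt{\beta\gamma}$ and $a=(\gamma K-1)/b$. The process $\sqrt{\gamma/\beta}\,X_{t/b}$ solves
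\begin{equation}\label{eq:norm}
dX_t(i)=\big[(k*X_t)(i)-X_t(i)^2\big]dt+\sqrt{2X_t(i)}\,dB_t(i),\qquad k=a\delta_0+\sum_{j\geq1}\frac{\alpha_j}{b}u_j .
\end{equation}
From now on we work with \eqref{eq:norm}, and we write $\alpha_j$ and $c_j$ for $\alpha_j/b$ and $c_j/b$. This changes neither $c_n\chi_n$ nor the hypotheses of our theorems. We use $a$ as the parameter and denote its critical value by $a_c$. The level $n$ process has kernel $k_n=a\delta_0+\sum_{j\leq n}\alpha_ju_j$ and generator
\[
\Gen_nf(x)=\sum_i\Big(\big[(k_n*x)(i)-x(i)^2\big]\partial_if(x)+x(i)\,\partial_i^2f(x)\Big).
\]
The letter $C$ denotes finite constants that depend only on $N$, $a$ and the sequence $(\alpha_j)$. We set $A=|a|+c_0+1$ and $L=A/(1-e^{-A})$.

By the Yamada--Watanabe comparison argument, as in the proof of \cite[Lemma 3.3]{HW07}, solutions with the same Brownian motions are monotone in the kernel. If $X'\leq X$ have kernels $k'\leq k$ and the same initial state, then
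\[
\tfrac{d}{dt}\E|X_t-X'_t|\leq A\,\E|X_t-X'_t|+|k-k'|\,\E|X'_t| .
\]
Hence $X_t$ depends continuously on $a$ in $L^1$, and the level $n$ processes increase to $X$ in $L^1$.

The total mass is dominated by a Feller diffusion with growth rate $A$. Recall that the solution of $dy_t=(Ay_t+g(t))dt+\sqrt{2y_t}\,dW_t$ satisfies
\begin{equation}\label{eq:feller}
\P[y_T=0]=\exp\Big(-y_0v(T)-\int_0^Tg(u)v(T-u)\,du\Big),\qquad v(t)=\frac{A}{1-e^{-At}},
\end{equation}
and note that $v(t)\leq L$ for $t\geq1$. So, on every level and for the full process,
\begin{equation}\label{eq:L}
\E^x|X_t|\leq e^{At}|x|,\qquad \P^x[X_1\neq0]\leq1-e^{-L|x|}.
\end{equation}
The martingale $\theta(X_t)$ converges to the indicator of survival, and $\theta(x)\leq L|x|$. Therefore survival is almost surely equivalent to $Z=\infty$.

\begin{lemma}\label{l:moments}
Let $j\leq n$ and $x\in[0,\infty)^{G_n}$. Then
\[
\E_j^x\big[e^{Z_t}\big]\leq e^{|x|+CV_nt}\quad(t\geq0),\qquad \E_j^x\big[e^{|X_t|}\big]\leq e^{CV_n}\quad(t\geq1).
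\]
\end{lemma}
\begin{proof}
Since $\sum_ix(i)^2\geq|x|^2/V_n$, we have for $g\geq0$
\[
\Gen_je^{g|x|}\leq e^{g|x|}\big((Ag+g^2)|x|-g|x|^2/V_n\big).
\]
For $g=1$ the bracket is at most $CV_n-|x|$. So $\exp(|X_t|+Z_t-CV_nt)$ is a supermartingale, which gives the first bound. For $g=t^2$ with $t\leq1$, maximizing over $|x|$ gives
\[
(\partial_t+\Gen_j)e^{t^2|x|}\leq\tfrac14(3+A)^2V_n\,e^{t^2|x|}.
\]
This yields the second bound for $t=1$, uniformly in $x$. The Markov property extends it to $t\geq1$.
\end{proof}

By Jensen's inequality and \eqref{eq:L},
\begin{equation}\label{eq:down}
\E_n^x|X_t|\leq CV_n\quad(t\geq1),\qquad F_n(2)\geq e^{-CV_n}.
\end{equation}
The Markov property gives $1-F_n(s+t)\leq(1-F_n(s))(1-F_n(t))$. Hence a block dies out almost surely, and
\begin{equation}\label{eq:super}
F_n(t)\geq\tfrac14\min\big\{1,\tfrac ts F_n(s)\big\}\qquad(t\geq s).
\end{equation}

We will use self-duality in finite volume. Let $j\leq n$, and let $Y$ be a level $j$ process on $G_n$ with an additional constant drift $\iota\geq0$ in each coordinate. As $k_j$ is symmetric, applying the generator of $Y$ to $e^{-\scal xy}$ in the variable $y$ has the same effect as applying $\Gen_j-\iota|x|$ in the variable $x$. Both processes have finite moments of all orders, so It\^o's formula gives
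\begin{equation}\label{eq:dual}
\E_j^x\big[e^{-\scal{X_t}y-\iota Z_t}\big]=\E^y\big[e^{-\scal x{Y_t}}\big].
\end{equation}
For finitely supported $x$ and $\iota>0$ define
\[
\psi_j(x,\iota)=\E_j^x\big[e^{-\iota Z}\big].
\]
This function is a product over the $j$-blocks.

\begin{lemma}\label{l:psi}
Let $j\leq n$. On $[0,\infty)^{G_n}$, the function $\psi=\psi_j(\cdot,\iota)$ is smooth with bounded derivatives, convex, and invariant under translations by $G_n$. It satisfies
\[
\Gen_j\psi(x)=\iota|x|\,\psi(x),\qquad 0\leq-\partial_i\psi(x)\leq\iota\chi_j .
\]
\end{lemma}
\begin{proof}
Take $y=0$ in \eqref{eq:dual} and let $t\to\infty$. The moments of $Y_t$ stay bounded, by the calculation in Lemma~\ref{l:moments}. So $\psi(x)=\E[e^{-\scal x{Y_\infty}}]$ for a translation invariant equilibrium $Y_\infty$ with finite moments. This gives smoothness, convexity, invariance, and $0\leq-\partial_i\psi(x)\leq-\partial_i\psi(0)\leq\iota\chi_j$. The equation holds because $e^{-\iota Z_t}\psi(X_t)$ is a martingale.
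\end{proof}

\subsection{Comparison with a tree of block excursions}\label{ssec:tree}

The next lemma is the extinction bound of \cite{H12} with blocks in place of islands. For the contact process the same idea is used in \cite{AS10}.

\begin{lemma}\label{l:tree}
Suppose that $c_n\chi_n<1$ for some $n$ at the parameter $a$. Then there is $a''>a$ such that $\E^x[Z]<\infty$ for all $x$ and all parameters $a'\leq a''$. Consequently, \eqref{eq:all} holds whenever the population survives, and it holds at $a_c$ if $a_c<\infty$. Moreover, \eqref{eq:all} implies that
\begin{equation}\label{eq:long}
F_n(t)\leq CV_n\alpha_{n+1}t\qquad\text{for all }n\geq0,\ t\geq1 .
\end{equation}
\end{lemma}
\begin{proof}
Choose $a''>a$ with $\kappa:=(c_n+a''-a)\chi_n<1$. Let $n'>n$, and let $X$ be the level $n'$ process on $G_{n'}$ with parameter $a''$. Its kernel is $k_n+p$, where $p\geq0$ and $|p|\leq c_n+a''-a$. Let $\psi=\psi_n(\cdot,\iota)$, taken at the parameter $a$. By Lemma~\ref{l:psi}, the drift of $1-\psi(X_t)$ is at most $-\iota|X_t|(\psi(X_t)-\kappa)$. Hence
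\[
\int_0^t\E^x\big[|X_u|(\psi(X_u)-\kappa)\big]du\leq\frac{1-\psi(x)}\iota\leq\chi_n|x|.
\]
As $\iota\to0$ we have $\psi\to1$, so $(1-\kappa)\E^x[Z_t]\leq\chi_n|x|$. Let $t\to\infty$ and $n'\to\infty$, and use monotone approximation in $x$. This proves the first assertion. The second follows from it.

For the last assertion, \eqref{eq:down}, \eqref{eq:L} and the Markov property give, for $u\geq1$,
\[
\E_n^{\eps\delta_0}|X_{u+1}|\leq CV_n\,\P_n^{\eps\delta_0}[X_u\neq0]\leq CV_nL\eps\,(1-F_n(t))^{\lfloor(u-1)/t\rfloor}.
\]
Integrating over $u$, and using \eqref{eq:L} on $[0,2]$, we get $\chi_n\leq CV_nt/F_n(t)$. Now use $\chi_n\geq1/c_n$ and $c_n\leq C\alpha_{n+1}$.
\end{proof}

\subsection{Extinction of all sub-blocks}\label{ssec:upper}

We first bound the probability that migrants of higher level leave no descendants. We write $\P_\infty$ for $\P$ and put $c_\infty=0$.

\begin{lemma}\label{l:emigrants}
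Let $n<n'\leq\infty$, $t\geq0$, and let $x$ be finitely supported. Then
\[
\P_{n'}^x[X_{t+1}=0]\geq\E_n^x\big[\1_{\{X_t=0\}}\,e^{-L(c_n-c_{n'})Z_t}\big].
\]
In particular, $1-\theta(x)\geq\psi_n(x,Lc_n)$.
\end{lemma}
\begin{proof}
Let $n'<\infty$ and $p=k_{n'}-k_n$. Let $X$ be a level $n$ process. With Brownian motions $B'$ independent of $X$, let $D$ solve
\[
dD_u(i)=\big[(k_{n'}*D_u+p*X_u)(i)-D_u(i)^2-2D_u(i)X_u(i)\big]du+\sqrt{2D_u(i)}\,dB'_u(i),\qquad D_0=0.
\]
Then $X+D$ is a level $n'$ process. Given $X$, the mass $|D|$ is dominated by a Feller diffusion with immigration rate $|p|\,|X_u|$. On $\{X_t=0\}$, formula \eqref{eq:feller} therefore gives $\P[D_{t+1}=0\,|\,X]\geq e^{-L|p|Z_t}$.

For $n'=\infty$, use $\E_{n'}^x[e^{-\eta|X_{t+1}|}]\geq\P_{n'}^x[X_{t+1}=0]$. Let first $n'\to\infty$ and then $\eta\to\infty$. The last assertion follows as $t\to\infty$.
\end{proof}

\begin{lemma}\label{l:upper}
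For $n\geq1$ and $t\geq2$ we have
\[
F_n(t+2)\geq\tfrac14e^{-C\alpha_nV_nt}F_{n-1}(t)^N.
\]
\end{lemma}
\begin{proof}
From any initial state, $|X_1|\leq CV_n$ with probability at least $1/2$, by \eqref{eq:down}. So consider $x$ with $|x|\leq CV_n$. By independence of the sub-blocks and by \eqref{eq:down},
\[
\P_{n-1}^x[X_t=0]\geq F_{n-1}(t)^N\geq e^{-CV_n}.
\]
By Lemma~\ref{l:moments}, there is a constant $C'$ with $\P_{n-1}^x[Z_t>C'V_nt]\leq\frac12F_{n-1}(t)^N$. Lemma~\ref{l:emigrants} now gives $\P_n^x[X_{t+1}=0]\geq\frac12e^{-LC'\alpha_nV_nt}F_{n-1}(t)^N$.
\end{proof}

\subsection{Recolonization of sub-blocks}\label{ssec:lower}

In the spirit of Holley and Liggett (1978) \cite{HL78}, we obtain a test function from a measure for the dual process. Here that measure is the equilibrium of the previous level with immigration.

\begin{lemma}\label{l:lower}
Let $n\geq1$, $\lambda,\iota>0$ and $\iota'=\alpha_n/(\lambda V_n)$. Then for all $x\in[0,\infty)^{G_n}$
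\[
\psi_n(x,\iota)\leq\psi_{n-1}(x,\iota')+\frac{\iota'}{\iota}\,\psi_{n-1}(\lambda\1_n,\iota').
\]
\end{lemma}
\begin{proof}
Write $\psi=\psi_{n-1}(\cdot,\iota')$. By convexity and monotonicity,
\begin{equation}\label{eq:convex}
-\lambda\sum_{i\in G_n}\partial_i\psi(x)\geq\psi(x)-\psi(x+\lambda\1_n)\geq\psi(x)-\psi(\lambda\1_n).
\end{equation}
Together with Lemma~\ref{l:psi}, this gives
\[
\Gen_n\psi(x)=\iota'|x|\psi(x)+\frac{\alpha_n|x|}{V_n}\sum_{i\in G_n}\partial_i\psi(x)\leq\iota'|x|\,\psi(\lambda\1_n).
\]
So $h=\psi+(\iota'/\iota)\psi(\lambda\1_n)$ satisfies $\Gen_nh\leq\iota|x|h$, and $e^{-\iota Z_t}h(X_t)$ is a supermartingale under $\P_n$. Since $X$ is eventually $0$ and $h(0)\geq1$, we get $\psi_n(x,\iota)\leq h(x)$.
\end{proof}

Iterating the lemma gives a condition on a single block that implies survival. For $\lambda>0$ put
\[
\iota_n=\frac{\alpha_{n+1}}{\lambda V_{n+1}},\qquad f_n=\psi_n(\lambda\1_n,\iota_n),\qquad R_n=1+\frac{\iota_{n-1}}{\iota_n}=1+\frac{N\alpha_n}{\alpha_{n+1}} .
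\]

\begin{corollary}\label{c:finite}
The population survives if, for some $\lambda>0$ and some $n\geq0$,
\begin{equation}\label{eq:finite}
\frac1{V_n}\log\frac1{f_n}>\sum_{j>n}\frac{\log R_j}{V_j}.
\end{equation}
For fixed $\lambda$ and $n$, the set of parameters $a$ satisfying \eqref{eq:finite} is open.
\end{corollary}
\begin{proof}
Let $\kappa>0$ be the difference of the two sides of \eqref{eq:finite}. Since $\psi_{j-1}(\lambda\1_j,\iota_{j-1})=f_{j-1}^N$, Lemma~\ref{l:lower} gives $f_j\leq R_jf_{j-1}^N$. Taking logarithms and dividing by $V_j$, we obtain by induction
\[
f_j\leq R_jf_{j-1}^N\leq e^{-\kappa V_j}\qquad(j>n).
\]
Choose $n'>n$ with $\sum_{j\geq n'}e^{-\kappa V_j}\leq1/2$, and let $x=\lambda\1_{n'}$. For $j>n'$, Lemma~\ref{l:lower} gives $\psi_j(x,\iota_j)\leq\psi_{j-1}(x,\iota_{j-1})+e^{-\kappa V_j}$. Hence
\[
\E^x[e^{-\iota_jZ}]\leq\psi_j(x,\iota_j)\leq\tfrac12\qquad(j\geq n').
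\]
Since $\iota_j\to0$, this implies $\P^x[Z=\infty]\geq1/2$.

Finally, $f_n=\inf_T\E_n^{\lambda\1_n}[e^{-\iota_nZ_T}]$ is an infimum of continuous functions of $a$. It is therefore upper semicontinuous.
\end{proof}

\subsection{Loss of memory}\label{ssec:memory}

The next proposition says that a population which has lasted much longer than $V_n^4/\alpha_n$ is nearly as viable as the largest possible population.

The idea is as follows. The conditional probability of extinction is a bounded martingale, so its total quadratic variation is bounded. Whenever the population is alive but less viable than the largest one, migrants of level $n$ change this probability and add to the quadratic variation. So this cannot go on for long. The argument is related to the martingale proof of uniqueness of the infinite cluster by Aizenman, Kesten and Newman (1987) \cite{AKN87}, and to the two-ghost inequality of Hutchcroft (2020) \cite{Hu20}.

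\begin{proposition}\label{p:memory}
Let $n\geq1$, $4\leq s\leq e^{V_n}$ and $t\geq s$. Then for all $x\in[0,\infty)^{G_n}$
\begin{equation}\label{eq:memory}
\P_n^x[X_t\neq0]\geq\P_n^x[X_s\neq0]\,\big(1-F_n(t-s/4)\big)-\frac{CV_n^2}{\sqrt{\alpha_ns}} .
\end{equation}
Consequently,
\begin{equation}\label{eq:linear}
F_n(t)\leq\frac{4t}{s}\Big(F_n(s)+\frac{CV_n^2}{\sqrt{\alpha_ns}}\Big).
\end{equation}
\end{proposition}
\begin{proof}
We drop the index $n$ from $V_n$, $\alpha_n$, $k_n$, $\Gen_n$ and $F_n$. Put $q=k-a\delta_0$. This kernel is symmetric and satisfies $q\geq\alpha/V$ on $G_n$. Let $X$ and $Y$ be independent level $n$ processes started in $x$ and $\eta\1_n$. For $0\leq u\leq t$ and $z\in[0,\infty)^{G_n}$ define
\[
\varphi(u,z)=\E\big[e^{-\scal z{Y_{t-u}}}\big],\qquad w_j(u,z)=-\partial_j\varphi(u,z)=\E\big[Y_{t-u}(j)\,e^{-\scal z{Y_{t-u}}}\big].
\]
These functions are smooth. By the generator identity behind \eqref{eq:dual}, $(\partial_u+\Gen)\varphi=0$. So $\varphi(u,X_u)$ is a martingale with values in $[0,1]$. Its quadratic variation has density $2J(u,X_u)$, where $J(u,z)=\sum_jz(j)w_j(u,z)^2$. Therefore
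\begin{equation}\label{eq:QV}
\int_0^t\E\big[J(u,X_u)\big]du\leq1 .
\end{equation}
In the first step we replace the mass $z(j)$ in this bound by the rate at which mass arrives at $j$.

\emph{Step 1.} Differentiating $(\partial_u+\Gen)\varphi=0$ with respect to $z(j)$ gives
\[
(\partial_u+\Gen)w_j=-(k*w)(j)+2z(j)w_j-\partial_jw_j .
\]
By the product rule,
\begin{align*}
(\partial_u+\Gen)\big(z(j)w_j^2\big)={}&(k*z)(j)\,w_j^2-2z(j)w_j\,(k*w)(j)+2z(j)w_j\,\partial_jw_j\\
&+3z(j)^2w_j^2+2z(j)\sum_lz(l)(\partial_lw_j)^2 .
\end{align*}
We drop the last two terms and sum over $j$. In the second term we use $2w_jw_l\leq2w_j^2+\frac12w_l^2$. This yields
\begin{equation}\label{eq:J}
(\partial_u+\Gen)J\geq\frac12\sum_j(q*z)(j)\,w_j^2-\big(2|q|+|a|\big)J-2\sum_jz(j)w_j\,|\partial_jw_j| .
\end{equation}

Now let $u\in[s/2,s-1]$, so that $u\geq1$ and $t-u\geq1$. By translation invariance and \eqref{eq:down}, $w_j\leq\E[Y_{t-u}(j)]\leq C$. By Lemma~\ref{l:moments}, there is a constant $C'$ such that $\E\big[|Y_{t-u}|^2;\,|Y_{t-u}|>C'V\big]\leq e^{-V}$. Hence
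\[
|\partial_jw_j|=\E\big[Y_{t-u}(j)^2e^{-\scal z{Y_{t-u}}}\big]\leq C'Vw_j+e^{-V}.
\]
Since $(q*z)(j)\geq\alpha|z|/V$, inequality \eqref{eq:J} becomes
\[
(\partial_u+\Gen)J\geq\frac{\alpha}{2V}|z|\sum_jw_j^2-CVJ-Ce^{-V}|z| .
\]
Apply It\^o's formula to $J(u,X_u)$ on $[s/2,s-1]$. On this interval $0\leq\E J(u,X_u)\leq C\,\E|X_u|\leq CV$. With \eqref{eq:QV} and $s\leq e^V$ we obtain
\begin{equation}\label{eq:ghost}
\frac\alpha V\int_{s/2}^{s-1}\E\Big[|X_u|\sum_jw_j(u,X_u)^2\Big]du\leq CV .
\end{equation}

\emph{Step 2.} The interval has length at least $s/4$, and $(\sum_jw_j)^2\leq V\sum_jw_j^2$. So there is $u\in[s/2,s-1]$ with $\E[|X_u|(\sum_jw_j)^2]\leq CV^3/(\alpha s)$. By the Cauchy--Schwarz inequality and $\E|X_u|\leq CV$,
\begin{equation}\label{eq:twoarm}
\E\big[|X_u|\,|Y_{t-u}|\,e^{-\scal{X_u}{Y_{t-u}}}\big]=\E\Big[|X_u|\sum_jw_j(u,X_u)\Big]\leq\frac{CV^2}{\sqrt{\alpha s}} .
\end{equation}
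Put $g(z)=1-e^{-L|z|}$, so that $g(z)\leq\min\{1,L|z|\}$. By the martingale property of $\varphi(u,X_u)$,
\begin{align*}
\P[X_t\neq0]&\geq\E\big[1-e^{-\eta|X_t|}\big]=\E\big[1-e^{-\scal{X_u}{Y_{t-u}}}\big]\\
&\geq\E\big[g(X_u)g(Y_{t-u})\big(1-e^{-\scal{X_u}{Y_{t-u}}}\big)\big]
\geq\E[g(X_u)]\,\E[g(Y_{t-u})]-\frac{CV^2}{\sqrt{\alpha s}} .
\end{align*}
By \eqref{eq:L}, we have
\[
\E[g(X_u)]\geq\P[X_{u+1}\neq0]\geq\P[X_s\neq0],\qquad \E[g(Y_{t-u})]\geq\P[Y_{t-s/4}\neq0].
\]
As $\eta\to\infty$, the last probability increases to $1-F(t-s/4)$. No constant depends on $\eta$, so \eqref{eq:memory} follows.

Taking the supremum over $x$ in \eqref{eq:memory} gives $F(t)\leq F(t-s/4)+F(s)+CV^2/\sqrt{\alpha s}$. We iterate this until the time argument is below $s$. That takes at most $4t/s-3$ steps and proves \eqref{eq:linear}.
\end{proof}

\section{Survival and extinction}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:criterion}}

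Suppose that \eqref{eq:sum} holds. Since $\log R_j\leq C+\log^+(1/\alpha_{j+1})$, the series $\sum_jV_j^{-1}\log R_j$ converges. It does not depend on $a$.

Take $\lambda=1$ and $n=0$ in Corollary~\ref{c:finite}. As in Lemma~\ref{l:psi}, $f_0=\E[e^{-Y}]$, where $Y$ is the equilibrium of $dY=(\iota_0+aY-Y^2)dt+\sqrt{2Y}dB$. Its density is proportional to $y^{\iota_0-1}e^{ay-y^2/2}$, so $f_0\to0$ as $a\to\infty$. Thus \eqref{eq:finite} holds for large $a$, and $a_c<\infty$.

Conversely, suppose that the population survives for some $a$. Then \eqref{eq:long} holds. Put
\[
T_n=\alpha_n^{-1/2},\qquad h_n=\frac{F_n(T_n+2)}{T_n+2}\in(0,1].
\]
By Assumption~\ref{a:rates}, $T_n\geq T_{n-1}+2$ for large $n$, and we consider only such $n$. By \eqref{eq:long}, $T_nh_{n-1}\leq CV_n\alpha_nT_n\leq CV_n$. So \eqref{eq:super} gives $F_{n-1}(T_n)\geq T_nh_{n-1}/(CV_n)$. Lemma~\ref{l:upper} then yields
\[
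h_n\geq\frac{1}{8T_n}\,e^{-CV_n\sqrt{\alpha_n}}\Big(\frac{T_nh_{n-1}}{CV_n}\Big)^N .
\]
The nonnegative numbers $\ell_n=V_n^{-1}\log(1/h_n)$ therefore satisfy
\[
\ell_n\leq\ell_{n-1}-\frac{N-1}{2V_n}\log\frac1{\alpha_n}+C\sqrt{\alpha_n}+\frac{Cn}{V_n}.
\]
The last two terms are summable in $n$. Summing over $n$ proves \eqref{eq:sum}.\qed

\subsection{Proof of Theorem~\ref{thm:jump}}

By Theorem~\ref{thm:criterion}, $a_c<\infty$. By Lemma~\ref{l:tree}, condition \eqref{eq:all} is necessary for survival and holds at $a_c$. It remains to show that \eqref{eq:all} implies survival. So assume \eqref{eq:all}, and hence \eqref{eq:long}. Define two time scales
\[
t_n=\frac1{V_n\alpha_n},\qquad T_n=\frac{V_n^6}{\alpha_n}.
\]
By \eqref{eq:sum}, $\log(1/\alpha_{n+1})=o(V_n)$. Together with \eqref{eq:fast}, this shows that $t_{n+1}$ and $T_n$ lie in $[4,e^{V_n}]$ for large $n$, and that $T_n$ eventually increases to infinity. In what follows, $n$ is large.

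\emph{Step 1: blocks outlive $t_{n+1}$.} By Lemma~\ref{l:upper}, \eqref{eq:long} and \eqref{eq:fast},
\[
F_{n-1}(t_n)^N\leq CF_n(t_n+2)\leq C\frac{\alpha_{n+1}}{\alpha_n}\leq CV_n^{-11N}.
\]
After a shift of the index, this says that $F_n(t_{n+1})\leq CV_n^{-11}$.

\emph{Step 2: blocks outlive $T_{n+1}$.} Apply \eqref{eq:linear} with $s=t_{n+1}$ and $t=T_{n+1}=V_{n+1}^7t_{n+1}$. Since $N\geq2$, condition \eqref{eq:fast} gives
\[
\frac{V_n^2}{\sqrt{\alpha_nt_{n+1}}}=V_n^2\Big(\frac{V_{n+1}\alpha_{n+1}}{\alpha_n}\Big)^{1/2}\leq CV_n^{-17/2}.
\]
Therefore
\begin{equation}\label{eq:step2}
F_n(T_{n+1})\leq CV_n^7\big(V_n^{-11}+V_n^{-17/2}\big)\leq\frac C{V_n}.
\end{equation}

\emph{Step 3: the population passes from level to level.} Apply \eqref{eq:memory} with $s=T_n$ and $t=T_{n+1}$. The error term is $C/V_n$. By \eqref{eq:step2}, and since the level $n$ process dominates the level $n-1$ process,
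\begin{equation}\label{eq:step3}
\P_n^x[X_{T_{n+1}}\neq0]\geq\P_{n-1}^x[X_{T_n}\neq0]-\frac C{V_n}\qquad\text{for all }x\in[0,\infty)^{G_n}.
\end{equation}
Choose $n_0$ so large that $\sum_{n\geq n_0}C/V_n\leq1/8$ for the constants in \eqref{eq:step2} and \eqref{eq:step3}. By \eqref{eq:step2}, there is $x\in[0,\infty)^{G_{n_0}}$ with $\P_{n_0}^x[X_{T_{n_0+1}}\neq0]\geq3/4$. Then \eqref{eq:step3} gives
\[
\P^x[X_{T_{n+1}}\neq0]\geq\P_n^x[X_{T_{n+1}}\neq0]\geq\tfrac12\qquad\text{for all }n\geq n_0 .
\]
Hence $\theta(x)\geq1/2$.\qed

\subsection{Proof of Theorem~\ref{thm:cont}}

By hypothesis $R=\sup_nR_n<\infty$. So \eqref{eq:sum} holds and $a_c<\infty$. Moreover, \eqref{eq:finite} holds as soon as
\[
f_n<\eps_0:=R^{-1/(N-1)}.
\]
Following the strategy of \cite{BG90}, we show that survival implies this finite-size condition.

Suppose that the population survives at $a$. On the event of survival $\theta(X_t)\to1$, and $\theta$ is continuous. So there is a finitely supported $x$ with $1-\theta(x)<\eps_0$. Let $n$ be so large that $G_n$ contains the support of $x$, and put $\lambda=|x|/V_n$. Then $\lambda\1_n$ is the average of the translates of $x$ by $G_n$. By convexity and translation invariance,
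\begin{equation}\label{eq:average}
f_n=\psi_n(\lambda\1_n,\iota_n)\leq\psi_n(x,\iota_n).
\end{equation}
Here $\iota_n=\alpha_{n+1}/(N|x|)\geq\eps Lc_n$ for some $\eps\in(0,1]$ that does not depend on $n$. Use the Markov property at a time $T$, then Jensen's inequality, and then Lemma~\ref{l:emigrants}. This gives
\[
\psi_n(x,\iota_n)\leq\E_n^x\big[\psi_n(X_T,Lc_n)^\eps\big]\leq\E_n^x\big[(1-\theta(X_T))^\eps\big].
\]
As $n\to\infty$, the right-hand side converges to $\E^x[(1-\theta(X_T))^\eps]$. As $T\to\infty$, this converges to $1-\theta(x)$, because $1-\theta(X_T)$ tends to the indicator of extinction. Hence $f_n<\eps_0$ for large $n$.

By Corollary~\ref{c:finite}, the population also survives for slightly smaller parameters. So $a>a_c$, which means that the population dies out at $a_c$. Finally, \eqref{eq:L} shows that $\theta(x)=\inf_t\E^x[1-e^{-L|X_t|}]$. Thus $\theta(x)$ is upper semicontinuous in $a$, and it tends to $0$ as $a\downarrow a_c$.\qed

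\section{The contact process}\label{sec:contact}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Let $X$ now be the contact process in its graphical representation \cite{L85}, with $-\delta$ in the role of $a$. States are finite subsets of $G$, and $|X_t|$ is the number of infected sites. The level $n$ process uses only the infection arrows belonging to $\alpha_ju_j$ with $j\leq n$. We define $Z$, $\theta$, $F_n$ and $\psi_n$ as before, and we put $\chi_n=\E_n^{\{0\}}[Z]$. Inequality \eqref{eq:super} still holds. We check the other estimates of Section~\ref{sec:block}.

\emph{Lemma~\ref{l:tree}.} The level $n$ clusters started by arrows of higher level are dominated by a Galton--Watson process with mean offspring $c_n\chi_n$. As the level $n$ process is a finite Markov chain, $\chi_n$ is continuous in $\delta$. Also $\chi_n\leq V_nt/F_n(t)$. The lemma follows, including \eqref{eq:long}.

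\emph{Lemmas~\ref{l:emigrants} and~\ref{l:upper}.} Given the level $n$ process, the probability that no arrow of level in $(n,n']$ leaves it before time $t$ is $e^{-(c_n-c_{n'})Z_t}$. So Lemma~\ref{l:emigrants} holds with $L=1$. Since $Z_t\leq V_nt$ on $G_n$, Lemma~\ref{l:upper} follows.

\emph{Lemma~\ref{l:lower} and Corollary~\ref{c:finite}.} By self-duality, $\psi_j(S,\iota)=\P[S\cap Y=\emptyset]$. Here $Y$ is the equilibrium of the level $j$ process with additional spontaneous infections at rate $\iota$. For $\lambda\in(0,1]$, let $\lambda\1_n$ stand for the random set containing each site of $G_n$ independently with probability $\lambda$. Thus $\psi(\lambda\1_n)=\E[(1-\lambda)^{|Y|}]$, with $Y\subseteq G_n$. Since $\lambda|Y|\geq1-(1-\lambda)^{|Y|}$,
\[
\lambda\sum_{i\in G_n}\big(\psi(S)-\psi(S\cup\{i\})\big)=\lambda\,\E\big[|Y|;\,S\cap Y=\emptyset\big]\geq\psi(S)-\psi(\lambda\1_n).
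\]
This replaces \eqref{eq:convex}. The rest of both proofs is unchanged. For $\lambda=1$ we have $f_0=\delta/(\delta+\iota_0)$, which tends to $0$ as $\delta\to0$.

\emph{Proposition~\ref{p:memory}.} Let $\varphi(u,S)=\P_n^S[X_{t-u}=\emptyset]$. By self-duality, $\varphi(u,S)=\P[S\cap Y=\emptyset]$, where $Y$ is now the level $n$ process at time $t-u$ started from $G_n$. Hence
\[
\sum_{i\in G_n}\big(\varphi(u,S)-\varphi(u,S\cup\{i\})\big)\geq\varphi(u,S)-F_n(t-u)\geq0 .
\]
The martingale $\varphi(u,X_u)$ has expected quadratic variation at most one. As long as $X_u\neq\emptyset$, each healthy site of $G_n$ is infected at rate at least $\alpha_n/V_n$. By the Cauchy--Schwarz inequality,
\[
\int_0^t\E_n^S\Big[\1_{\{X_u\neq\emptyset\}}\big(\varphi(u,X_u)-F_n(t-u)\big)^2\Big]du\leq\frac{V_n^2}{\alpha_n}.
\]
So for some $u\in[s/2,s]$,
\[
\P_n^S[X_t\neq\emptyset]=\E_n^S\big[\1_{\{X_u\neq\emptyset\}}(1-\varphi(u,X_u))\big]\geq\P_n^S[X_u\neq\emptyset]\big(1-F_n(t-u)\big)-\frac{\sqrt2\,V_n}{\sqrt{\alpha_ns}} .
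\]
This implies \eqref{eq:memory} and \eqref{eq:linear}.

With these estimates, the proofs of Theorems~\ref{thm:criterion} and~\ref{thm:jump} apply without change. They give the first two assertions.

In the proof of Theorem~\ref{thm:cont}, only \eqref{eq:average} has to be replaced. Choose a finite set $S$ with $1-\theta(S)<\eps_0/4$, and choose $\mu$ with $e^{-\mu/(2|S|)}<\eps_0/2$. For large $n$ put $\lambda=\mu/V_n$, and let $Y\subseteq G_n$ be the equilibrium associated with $\psi_n(\cdot,\iota_n)$. Averaging over the translates of $S$ gives
\[
\psi_n(S,\iota_n)\geq\E\big[(1-|S||Y|/V_n)^+\big]\geq\tfrac12\,\P\big[|Y|\leq V_n/(2|S|)\big].
\]
Therefore $f_n=\E[(1-\lambda)^{|Y|}]\leq2\psi_n(S,\iota_n)+\eps_0/2$. As before, $\limsup_n\psi_n(S,\iota_n)\leq1-\theta(S)$. So $f_n<\eps_0$ for large $n$, and survival is an open condition in $\delta$. This proves the third assertion.
\end{proof}

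\end{document}
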